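\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Bm}{\mathbf B_-}
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}
\newenvironment{defn}[1]{\par\medskip\noindent{\bf #1.}\ }{\par\medskip}

\title{Line bundles that are big on countably many fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth projective family of complex fivefolds is constructed, with a line
bundle that is big on a countably infinite set of fibres and on no others.
A variant gives a line bundle that is nef outside a subvariety of arbitrarily
large codimension on the very general fibre, but is not movable on
infinitely many fibres. Thus bigness and movability of line bundles are not
constructible conditions in characteristic zero.
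\end{abstract}

\maketitle

\section*{\S 0 Introduction and statement of results}

Let $Y\to T$ be a smooth projective morphism of complex varieties, and $L$
a line bundle on $Y$. How does the positivity of $L_t$ depend on $t$?
Ampleness is a Zariski open condition. For the weaker kinds of positivity,
semicontinuity gives constant behaviour only outside \emph{countably} many
proper subvarieties of $T$. The problem is whether finitely many suffice.

\begin{defn}{0.0 Definition}
Let $M$ be a line bundle on a smooth projective variety. Its
{\bf diminished base locus} $\Bm(M)$ is the union of the stable base loci of
$M+A$, over all ample $\Q$-divisors $A$. We call $M$ {\bf movable} if
$\Bm(M)$ contains no divisor.
\end{defn}

Every curve on which $M$ has negative degree lies in $\Bm(M)$, and $M$ is
nef iff $\Bm(M)$ is empty. Movability is nefness in codimension one. See
\cite{ELMNP06}, \cite{Nakayama04}.

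Let $F=\Q(2^{1/9})\subset\C$, let $f_n$ be the Fibonacci numbers
($f_1=f_2=1$), and put
\[
S=\{f_{2n+2}/f_{2n} : n\ge 1\}=\{3,\ 8/3,\ 21/8,\ \dots\}.
\]
Below, $T$ is the complement in $\mathbb A^1_\C$ of nine points of
$F\setminus\Q$, specified in \S 1. The first result answers the question for
bigness.

\begin{stmt}{0.1 Theorem}
There is a smooth projective family $Y\to T$ of rational fivefolds, and a
line bundle $L$ on $Y$, such that:
\begin{enumerate}
\item $L_t$ is not big for $t\notin F$.
\item For $t\in\Q$, $L_t$ is big iff $t\in S$.
\end{enumerate}
\end{stmt}

The second answers it for movability.

\begin{stmt}{0.2 Theorem}
Let $c\ge 2$. There is a smooth projective family $Y\to T$ of rational
varieties of dimension $2c+3$, a line bundle $L$ on $Y$, and a closed subset
$Z\subset Y$, smooth over $T$ and of codimension $c$ in each fibre, such that:
\begin{enumerate}
\item $\Bm(L_t)\subset Z_t$ for $t\notin F$ and for $t\in\Q\setminus S$.
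\item For $t\in S$, $\Bm(L_t)$ contains a divisor.
\item For $t\in S$, there is a complete rational curve in
$Y_t\setminus Z_t$ on which $L$ has negative degree.
\end{enumerate}
\end{stmt}

A constructible subset of $T$ is finite or cofinite, so we have at once:

\begin{stmt}{0.3 Corollary}
For line bundles in smooth projective families over $\C$, neither bigness
nor movability is a constructible condition. In particular
$\operatorname{vol}(L_t)$ need not be constant on any non-empty Zariski open
set, even when it vanishes for very general $t$.
\end{stmt}

The closest earlier result is due to Lesieutre, \cite{Lesieutre14}. He found
an $\R$-divisor on the blowup of $\PP^2$ in ten points which is nef when the
points are very general, and not nef along countably many hypersurfaces in
the space of configurations. This settles the corresponding questions for
$\R$-divisors. His class is an irrational eigenvector, and no multiple of it
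is the class of a line bundle. In positive characteristic, Langer showed
that nefness of line bundles is not an open condition, see \cite{Langer13},
\cite{Langer15}. Those examples depend on the Frobenius. For the variation of
volumes in families see also \cite{Filipazzi20}. I know of no earlier example
as in (0.1) or (0.2) for line bundles in characteristic zero.

One case of the problem, the one raised in \cite[1.4.15]{Lazarsfeld04}, is
\emph{not} settled here:

\begin{stmt}{0.4 Question}
Is nefness of a line bundle a Zariski open condition in projective families
over $\C$?
\end{stmt}

By (0.2) the answer is no for the quasi-projective family
$Y\setminus Z\to T$, if nef means non-negative on complete curves. But in
these examples $L_t$ is never nef on $Z_t$.

The proofs start from an explicit version of Lesieutre's example, in which
the irrationality is quadratic. Let $\rho=(3+\sqrt5)/2$, the larger root of
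$r^2-3r+1$. Note $S\subset(\rho,3]$.

\begin{stmt}{0.5 Proposition}
There is a smooth projective family $X\to T$ of rational surfaces, with line
bundles $\beta_1,\beta_2$ satisfying $\beta_1^2=\beta_2^2=-2$ and
$\beta_1\cdot\beta_2=3$ on the fibres, such that the real classes
$D_r=\beta_1+r\beta_2$ have the following properties.
\begin{enumerate}
\item If $t\notin F$ or $t\in\Q\setminus S$, then $D_\rho$ is nef on $X_t$.
\item If $t=b/a\in S$, in lowest terms with $a>0$, then $X_t$ contains a
smooth rational curve $C$ of class $aD_t$, and $D_r$ is big for $1\le r<t$.
Moreover there is a nef real class $P$ on $X_t$ with $P\cdot D_r=t-r$ for
all $r\in\R$.
\end{enumerate}
\end{stmt}

To pass from $D_\rho$ to a line bundle I use a split projective bundle, a
device due to Cutkosky, \cite{Cutkosky86}. The tautological bundle on
$\PP(L_0\oplus L_1)$ is big iff some class on the segment from $L_0$ to $L_1$
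is big. The segment of classes $D_r$ is of no use by itself, as it crosses
into the big cone at $r=\rho$ on every fibre. So we work on $X_t\times X_t$,
with two rational segments that cross the ray of $D_\rho$ at the same
irrational moment, in opposite directions. On a very general fibre the two
classes are never big at the same time. For $t\in S$ they are.

\subsection*{Content overview}
The surfaces are constructed, and (0.5) is proved, in \S 1. The projective
bundles are introduced in \S 2, which contains the proof of (0.1). The proof
of (0.2) is in \S 3.

\subsection*{Notations and conventions}
The ground field is $\C$, and $t$ is always a closed point of $T$. Line
bundles are written additively, and the subscript $t$ is dropped when the
fibre is clear. $\PP(\mathcal E)$ is the bundle of rank one quotients. On
$X_t\times X_t$, $(x,y)$ denotes the class $p_1^*x+p_2^*y$.

\section*{\S 1 Proof of (0.5)}

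The first two lemmas below are standard for anticanonical rational surfaces,
cf.\ \cite{Harbourne85}. The proofs are short, so they are included.

\begin{defn}{1.0 The surfaces}
Let $\Gamma\subset\PP^2$ be the cuspidal cubic $y^2z=x^3$. Its smooth points
are $p(u)=(u:1:u^3)$, $u\in\C$. We have $\OO_\Gamma(1)=\OO_\Gamma(3p(0))$, and
$u\mapsto p(u)-p(0)$ is an isomorphism
$(\C,+)\to\operatorname{Pic}^0(\Gamma)$.

Put $u_i=2^{i/9}$ for $1\le i\le 8$, so $1,u_1,\dots,u_8$ is a basis of $F$
over $\Q$. Put
\[
u_9=t-2u_1-(u_3+\dots+u_8),\qquad u_{10}=-1-2u_2-(u_3+\dots+u_8).
\]
The ten numbers $u_i$ are distinct except for nine values of $t$, all in
$F\setminus\Q$. Let $T$ be the complement of these values, and $X$ the blowup
of $\PP^2\times T$ along the ten disjoint sections $p(u_i)$.

On $X_t$ write $H$ for the class of a line, $E_i$ for the exceptional curves
and $K$ for the canonical class. Then $K^2=-1$. The strict transform of
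$\Gamma$ is isomorphic to $\Gamma$ and has class $-K$. We again call it
$\Gamma$. If $\alpha=dH-\sum m_iE_i$ is an integral class with
$K\cdot\alpha=0$, then $\OO_\Gamma(\alpha)$ is trivial iff
\[
w(\alpha):=\sum m_iu_i
\]
is zero. Define
\begin{align*}
\beta_1&=3H-2E_1-(E_3+\dots+E_8)-E_9,\\
\beta_2&=3H-2E_2-(E_3+\dots+E_8)-E_{10}.
\end{align*}
Then $K\cdot\beta_i=0$, $\beta_i^2=-2$, $\beta_1\cdot\beta_2=3$,
$w(\beta_1)=t$ and $w(\beta_2)=-1$. Hence
\begin{equation}
D_r\cdot D_s=-2+3(r+s)-2rs,\qquad D_r\cdot D_\rho=\sqrt5\,(\rho-r).
\tag{1.0.1}
\end{equation}
\end{defn}

\begin{stmt}{1.1 Lemma}
Let $D$ be a real class on $X_t$ with $K\cdot D=0$, $D^2\ge0$ and
$H\cdot D>0$. If $C$ is an irreducible curve with $D\cdot C<0$, then $C$ is
smooth and rational, and
\[
C^2=-2,\qquad K\cdot C=0,\qquad w(C)=0.
\]
\end{stmt}

\begin{proof}
By the Hodge index theorem, any two classes in the cone
$\mathcal P=\{x: x^2\ge0,\ H\cdot x\ge0\}$ have non-negative product. Since
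$D\in\mathcal P$ and $H\cdot C\ge0$, we must have $C^2<0$. As
$D\cdot\Gamma=0$, we have $C\ne\Gamma$, and so $K\cdot C\le0$. By adjunction
$C$ is smooth and rational, and $(C^2,K\cdot C)$ is $(-1,-1)$ or $(-2,0)$.

In the first case $(C-K)^2=-1+2-1=0$ and $H\cdot(C-K)>0$. Thus
$C-K\in\mathcal P$, and $D\cdot C=D\cdot(C-K)\ge0$, a contradiction. In the
second case $C$ is disjoint from $\Gamma$, so $w(C)=0$.
\end{proof}

\begin{stmt}{1.2 Lemma}
An integral class $\alpha$ on $X_t$ with $\alpha^2=-2$, $K\cdot\alpha=0$,
$w(\alpha)=0$ and $H\cdot\alpha>0$ is effective.
\end{stmt}

\begin{proof}
Since $w(\alpha)=0$ there is an exact sequence
\[
0\to\OO(\alpha+K)\to\OO(\alpha)\to\OO_\Gamma\to0 .
\]
The classes $-\alpha$ and $K-\alpha$ have negative product with $H$. So by
Serre duality $H^2(\alpha+K)=H^2(\alpha)=0$. In particular $H^1(\alpha)$
surjects onto $H^1(\OO_\Gamma)=\C$. By Riemann--Roch $\chi(\OO(\alpha))=0$,
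and so $h^0(\alpha)=h^1(\alpha)\ge1$.
\end{proof}

\begin{stmt}{1.3 Lemma}
Let $\alpha$ be an integral class on $X_t$ with $K\cdot\alpha=0$ and
$w(\alpha)=0$. If $t\notin F$ then $\alpha=0$. If $t\in\Q$ then
$\alpha=a\beta_1+b\beta_2$ for integers $a,b$ with $b=at$.
\end{stmt}

\begin{proof}
Let $a=m_9$, $b=m_{10}$ and $\alpha'=\alpha-a\beta_1-b\beta_2$. Then
$\alpha'=d'H-\sum_{i\le8}m_i'E_i$, and
\[
0=w(\alpha)=at-b+\sum_{i\le8}m_i'u_i .
\]
If $t\notin F$ this forces $a=0$. So in either case $at-b$ is rational. By
the linear independence of $1,u_1,\dots,u_8$ we get $b=at$ and $m_i'=0$ for
all $i$. Finally $K\cdot\alpha'=0$ gives $d'=0$.
\end{proof}

\begin{stmt}{1.4 Lemma}
The integer solutions of $a^2-3ab+b^2=1$ with $0<a<b$ are the pairs
$(f_{2n},f_{2n+2})$, $n\ge1$.
\end{stmt}

\begin{proof}
The substitution $(a,b)\mapsto(b,3b-a)$ preserves the equation, and carries
$(0,1)$ successively to the stated pairs. Conversely, for a solution with
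$0<a<b$ we have $b(3a-b)=a^2-1$, so $0\le 3a-b<a$. Thus repeating the inverse
substitution $(a,b)\mapsto(3a-b,a)$ leads to $(0,1)$.
\end{proof}

\begin{proof}[Proof of (0.5)]
Note $D_\rho$ satisfies the hypotheses of (1.1).

(1) Suppose $D_\rho\cdot C<0$ for an irreducible curve $C\subset X_t$. By
(1.1) and (1.3) this is impossible for $t\notin F$. If $t\in\Q$, the same
lemmas show that $C$ has class $a\beta_1+b\beta_2=aD_t$, with
$a^2-3ab+b^2=1$. In particular $a\ne0$. The equation rules out $ab<0$, and
$H\cdot C=3(a+b)\ge0$, so $a>0$. By (1.0.1), $t>\rho$. So $b>a$, and $t\in S$
by (1.4).

(2) Let $t=b/a\in S$. The pairs in (1.4) are coprime, so $a^2-3ab+b^2=1$. By
(1.2) the class $\alpha=aD_t$ is effective. By (1.0.1),
$D_\rho\cdot\alpha<0$, so $D_\rho\cdot C<0$ for some irreducible curve $C$.
By (1.3), the only classes of square $-2$ that are orthogonal to $K$ and
killed by $w$ are $\pm\alpha$, and $-\alpha$ is not effective. So by (1.1),
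$C$ is a smooth rational curve of class $\alpha$, and every curve satisfying
the conclusion of (1.1) has this class.

As $D_1^2=2$ and $H\cdot D_1>0$, $D_1$ is big. For $1\le r<t$, $D_r$ is a
positive multiple of $D_1$ plus a non-negative multiple of $C$, and so is big.

Finally let $P'=D_1+\frac12(D_1\cdot C)\,C$. Here $D_1\cdot C=a+b>0$. We have
$P'\cdot C=0$, $K\cdot P'=0$, $H\cdot P'>0$ and
\[
(P')^2=P'\cdot D_1=2+\tfrac12(a+b)^2>0 .
\]
By (1.1) a curve on which $P'$ is negative would have class $\alpha$, which
is absurd. So $P'$ is nef. The affine function $r\mapsto P'\cdot D_r$ is
positive at $1$ and zero at $t$. Thus a positive multiple of $P'$ is the
required class $P$.
\end{proof}

\section*{\S 2 Proof of (0.1)}

\begin{defn}{2.0 The projective bundles}
Let $B=X\times_TX$. For $r\in\R$ put
\[
D_r'=(r-1)\beta_1+(2r-1)\beta_2,\qquad M_r=(D_r,D_r').
\]
$M_r$ is an affine function of $r$. The classes
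\[
L_0:=M_2=(\beta_1+2\beta_2,\ \beta_1+3\beta_2),\qquad
L_1:=M_3=(\beta_1+3\beta_2,\ 2\beta_1+5\beta_2)
\]
are line bundles on $B$, and $M_r=(3-r)L_0+(r-2)L_1$. Since
$2\rho-1=\rho(\rho-1)$,
\begin{equation}
M_\rho=(D_\rho,\ (\rho-1)D_\rho). \tag{2.0.1}
\end{equation}
A direct calculation gives, for all real $r,s$,
\begin{equation}
D_r'\cdot D_s=(4-s)(r-s)-(s^2-3s+1). \tag{2.0.2}
\end{equation}

Fix $c\ge1$. Let
\[
\pi: Y=\PP(L_0^{\oplus c}\oplus L_1^{\oplus c})\to B,\qquad L=\OO_Y(1).
\]
$Y\to T$ is smooth and projective, with rational fibres of dimension $2c+3$.
The summands give homogeneous coordinates
\[
\xi_1,\dots,\xi_c\in H^0(L-\pi^*L_0),\qquad
\eta_1,\dots,\eta_c\in H^0(L-\pi^*L_1).
\]
Let $Z$ be the union of the two disjoint subbundles $\{\xi=0\}$ and
$\{\eta=0\}$. Each has codimension $c$. For a line bundle $N$ on $B_t$ and
$m\ge0$,
\begin{equation}
H^0(Y_t,\,mL+\pi^*N)=\bigoplus_{i+j=m}H^0(B_t,\,iL_0+jL_1+N)\otimes V_{i,j},
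\tag{2.0.3}
\end{equation}
where $V_{i,j}$ is the space of forms of degree $i$ in $\xi$ and $j$ in
$\eta$. On each $B_t$ we fix an ample line bundle $A$ such that $L+\pi^*A$ is
ample on $Y_t$.
\end{defn}

\begin{stmt}{2.1 Lemma}
Let $G$ be an effective divisor of class $(x,y)$ on $B_t$. Then $x$ and $y$
have non-negative product with every nef class on $X_t$. If $C\subset X_t$
is an irreducible curve and $G$ does not contain $X_t\times C$, then
$y\cdot C\ge0$.
\end{stmt}

\begin{proof}
Restrict $G$ to $X_t\times\{q\}$, to $\{q\}\times X_t$ and to
$\{q\}\times C$, for general $q\in X_t$.
\end{proof}

\begin{stmt}{2.2 Lemma}
If $D_\rho$ is nef on $X_t$, then $L_t$ is not big.
\end{stmt}

\begin{proof}
Consider the linear form
\[
\ell(x,y)=\frac{4-\rho}{\sqrt5}\;x\cdot D_\rho+y\cdot D_\rho .
\]
It is non-negative on effective divisors, by (2.1). As $D_\rho$ is nef and
non-zero, $\ell(A)>0$. By (1.0.1) and (2.0.2),
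\[
\ell(M_r)=(4-\rho)(\rho-r)+(4-\rho)(r-\rho)=0
\]
for all $r$. Thus $\ell(iL_0+jL_1-A)<0$ for all $i,j$. By (2.0.3),
$mL-\pi^*A$ has no non-zero section for any $m>0$. So $L_t$ is not big, by
Kodaira's lemma.
\end{proof}

\begin{stmt}{2.3 Lemma}
If $t\in S$, then $L_t$ is big.
\end{stmt}

\begin{proof}
We have $1<\rho<t$, so $D_\rho$ is big by (0.5)(2). By (2.0.1), $M_\rho$ is
big on $B_t$. The big cone is open, so $M_r$ is big for some rational
$r\in(2,3)$. Now
\[
L-\pi^*M_r=(3-r)(L-\pi^*L_0)+(r-2)(L-\pi^*L_1)
\]
is $\Q$-effective, and $kM_r-A$ is $\Q$-effective for $k\gg0$. Hence
\[
(k+1)L=(L+\pi^*A)+k(L-\pi^*M_r)+\pi^*(kM_r-A)
\]
is the sum of an ample class and a $\Q$-effective class.
\end{proof}

\begin{proof}[Proof of (0.1)]
Take $c=1$, and combine (0.5)(1), (2.2) and (2.3).
\end{proof}

\section*{\S 3 Proof of (0.2)}

We keep the notation of (2.0). In view of (0.5)(1), the three lemmas below
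are the three assertions of (0.2).

\begin{stmt}{3.1 Lemma}
If $D_\rho$ is nef on $X_t$, then $\Bm(L_t)\subset Z_t$.
\end{stmt}

\begin{proof}
Let $A'$ be an ample $\Q$-divisor on $Y_t$. Choose a rational $\delta>0$ so
that $A'-\delta\pi^*A$ is ample. It suffices to show that the stable base
locus of $L+\delta\pi^*A$ lies in $Z_t$.

By (2.0.1), $M_\rho$ is nef, so $M_\rho+\delta A$ is ample. Therefore
$M_r+\delta A$ is ample for some rational $r\in(2,3)$. Take $m>0$
sufficiently divisible, and let $i=m(3-r)$, $j=m(r-2)$. Then
\[
iL_0+jL_1+m\delta A=m(M_r+\delta A)
\]
is globally generated. The products of its sections with the monomials
$\xi_k^i\eta_l^j$ are sections of $m(L+\delta\pi^*A)$. They have no common
zero outside $Z_t$.
\end{proof}

For the rest of the section $t=b/a\in S$, and $C$, $P$ are as in (0.5)(2).
Note that $t^2-3t+1=1/a^2$, and that $4-t$ and $2t-3$ are positive.

\begin{stmt}{3.2 Lemma}
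$\Bm(L_t)$ contains the divisor $\pi^{-1}(X_t\times C)$.
\end{stmt}

\begin{proof}
Consider the linear form
\[
\ell_t(x,y)=(4-t)\,x\cdot P+y\cdot D_t .
\]
Since $P$ is nef and $C$ has class $aD_t$, (2.1) shows that an effective
divisor on which $\ell_t$ is negative contains $X_t\times C$. By (2.0.2),
\[
\ell_t(M_r)=(4-t)(t-r)+(4-t)(r-t)-\frac1{a^2}=-\frac1{a^2}
\]
for all $r$. Choose a rational $\delta>0$ with
$\delta\,\ell_t(A)<(1+\delta)/a^2$. If $i+j=m(1+\delta)$ with $m>0$, then
\[
\ell_t(iL_0+jL_1+m\delta A)<0 .
\]
So by (2.0.3), every section of every integral multiple of
$L+\delta(L+\pi^*A)$ vanishes on $\pi^{-1}(X_t\times C)$. As $L+\pi^*A$ is
ample, this proves the lemma.
\end{proof}

\begin{stmt}{3.3 Lemma}
There is a map $\PP^1\to Y_t\setminus Z_t$ under which $L$ pulls back to a
line bundle of negative degree.
\end{stmt}

\begin{proof}
Since $C\cong\PP^1$, there is a map $g:\PP^1\to C\times C\subset B_t$ whose
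two components have the positive degrees $a(4-t)$ and $a(2t-3)$. Then
\[
\deg g^*M_r=a^2\big((4-t)\,D_r\cdot D_t+(2t-3)\,D_r'\cdot D_t\big).
\]
By (1.0.1) and (2.0.2), the coefficient of $r$ is $-(2t-3)$ in
$D_r\cdot D_t$ and $4-t$ in $D_r'\cdot D_t$. So this degree is a constant
$e$, independent of $r$. Evaluating at $r=\rho$, and using (2.0.1) and
$D_\rho\cdot D_t<0$, we find $e<0$.

Thus $g^*(L_0^{\oplus c}\oplus L_1^{\oplus c})\cong\OO(e)^{\oplus 2c}$. The
quotient $\OO(e)^{\oplus2c}\to\OO(e)$ given by the sum of the coordinates
defines a lift of $g$ to $Y_t$. None of the $\xi_k$ or $\eta_l$ vanishes at
any point of this lift, so it misses $Z_t$. The pullback of $L$ is $\OO(e)$.
\end{proof}

\end{document}
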